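\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\pp}{\mathcal P}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Mirror pairs made to measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two closed simply connected $6$-manifolds carry dual $3$-torus fibrations over $S^3$, with sections and with the standard singular fibers over a trivalent graph, if and only if they are spin and their even and odd integral cohomology groups are exchanged. This proves the topological Strominger-Yau-Zaslow conjecture for every pair of simply connected Calabi-Yau threefolds with mirror Hodge numbers and isomorphic torsion. It also gives every simply connected Calabi-Yau threefold a torus fibration with discriminant of codimension~2.
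\end{abstract}
\maketitle

\section{Introduction}
Strominger, Yau and Zaslow \cite{SYZ} predict that mirror Calabi-Yau threefolds are fibered by dual tori over a common base. Gross \cite{G3} gave the topological part of this prediction a precise form. The base is $S^3$, the discriminant is a trivalent graph, and duality exchanges its positive and negative vertices. We call such maps \emph{SYZ fibrations}. Our main result, Theorem~\ref{thm:main}, says that closed simply connected $6$-manifolds $M$ and $\check M$ carry dual SYZ fibrations exactly when both are spin and
\begin{equation}\label{eq:mirror}
\begin{gathered}
b_3(M)=2b_2(\check M)+2,\qquad b_3(\check M)=2b_2(M)+2,\\
\Tors H_2(M)\cong\Tors H_2(\check M).
\end{gathered}
\end{equation}
For Calabi-Yau threefolds the first line is the exchange of $h^{1,1}$ and $h^{2,1}$. So every simply connected pair that passes the cohomological test is a topological SYZ pair, no matter how it was found. Moreover, every simply connected Calabi-Yau threefold has an SYZ fibration, even if it is rigid or has no known mirror.

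The exchange of cohomology under duality is due to Gross \cite{G1,G2}. The new part is the converse. The earlier constructions we know of rely on special geometry, usually toric. Gross and Wilson \cite{GW} treated Borcea-Voisin threefolds. Zharkov \cite{Zha} fibered toric hypersurfaces with discriminant of codimension one. Gross \cite{G3} obtained dual SYZ fibrations on the quintic and its mirror, and Ruan \cite{Ruan} studied Lagrangian fibrations of toric hypersurfaces. Casta\~no-Bernard and Matessi \cite{CM1} and Prince \cite{Prince} start from an integral affine manifold. Ruddat and Zharkov \cite{RZ1} isotoped the pair of pants so that it lies over the tropical hyperplane, and announced \cite{RZ2} fibrations for Gross-Siebert toric degenerations in all dimensions. Closest in spirit to the present paper is the work of Baier \cite{Baier}, who used knots as discriminants to fiber two manifolds which are not Calabi-Yau.

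The difficulty is that cohomology groups are far from determining a $6$-manifold. One also has to match the cubic form on $H^2$, the Pontryagin class and, if there is torsion, finer invariants. For the quintic Gross computed the cubic forms and Pontryagin classes from one explicit graph and applied Wall's classification \cite{Wall}. In general there is no graph to start from. Besides, both manifolds are read off from the same graph, so a change that improves one of them also affects the other.

We keep the idea of appealing to a classification theorem, but we record the invariants as a spin bordism class and never compute an intersection form. All bordism classes turn out to be generated by two toric pieces, which can be inserted on either side of the mirror by a fiber sum. This creates surplus homology. We remove it by zipping together two edges of the discriminant, which is the local move describing a conifold transition in \cite{G4,CM2}. The key fact is that, if the monodromy group is all of $\SL_3(\Z)$, \emph{every} class in $H_2$ can be killed by this move.

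Our fibrations are topological. We do not claim that they are Lagrangian. In general they cannot be, since \eqref{eq:mirror} allows $b_2=0$.

\section{Geometry of SYZ fibrations}

\subsection{Notations}
Homology has integer coefficients unless others are shown. Let $\Lambda=\Z^3$ with basis $e_1,e_2,e_3$, and let $\check\Lambda\cong\wedge^2\Lambda$ be the dual lattice. For primitive $m\in\Lambda$ and $n\in\check\Lambda$ with $\la n,m\ra=0$ we have the {\bf transvection}
$$T_{m,n}(x):=x+\la n,x\ra m.$$
The group $\SL(\Lambda)$ acts transitively on such pairs $(m,n)$ and is generated by the six {\bf elementary} transvections $T_{e_i,e_j^*}$.

Let $\Delta$ be a finite trivalent graph in the oriented sphere $B=S^3$. We allow circle components, and we require $(B,\Delta)$ to be locally diffeomorphic to $\R^3$ with a planar tropical line in it. We write $\iota\colon B_0=B\setminus\Delta\hookrightarrow B$ and $\pi=\pi_1(B_0)$. A {\bf meridian} is an element of $\pi$ which follows some path to an edge, goes once around the edge in either direction, and returns along the path.

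A {\bf monodromy graph} is such a graph together with a local system $L$ on $B_0$, given by $\rho\colon\pi\to\SL(\Lambda)$, which sends meridians to transvections. At each vertex the three local meridians with product $1$ have to be sent to
\begin{itemize}
\item $T_{m_i,n}$, where $m_1,m_2$ is a basis of $n^\perp$ and $m_1+m_2+m_3=0$ (a {\bf positive} vertex), or to
\item $T_{m,n_i}$, where $n_1,n_2$ is a basis of $m^\perp$ and $n_1+n_2+n_3=0$ (a {\bf negative} vertex).
\end{itemize}
The dual local system $\check L$ gives a monodromy graph with the signs of all vertices reversed. Up to isomorphism, the local system near a vertex depends only on the sign.

\subsection{The local models}
Each model is a proper map $f\colon V\to\R^3$ from a topological $6$-manifold. It comes with a closed {\bf critical locus} $C\subset V$ and a smooth structure on $V\setminus C$ for which $f$ is a submersion there. Its {\bf discriminant} is $f(C)$. An {\bf equivalence} of such maps is a diffeomorphism of the bases covered by a homeomorphism of the total spaces which matches the critical loci and is a diffeomorphism away from them. The models go back to Gross \cite{G3,G4}. For the negative one we use the version of \cite{RZ1,RZ2}.

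The {\bf edge model} is
$$V_0=\{uv=1+x\}\subset\C^2_{u,v}\times(\C^*)^2_{x,y},\qquad f_0=(|u|^2-|v|^2,\ \log|x|,\ \log|y|),$$
with $C=\{u=v=0\}$. Its discriminant is the third coordinate axis.

Next we identify $(\C^*)^2$ with $\R^2\times\T^2$. Let $Y_1,Y_2,Y_3\subset\R^2$ be the rays of the tropical line. Let $\Sigma\subset\T^2$ be the skeleton of the coamoeba, a theta graph whose complement is an open hexagon, and let $\Sigma_1,\Sigma_2,\Sigma_3$ be its three circles. By the main theorem of \cite{RZ1}, a homeomorphism $\Phi$ of $(\C^*)^2$ takes $\{1+x+y=0\}$ to the ober-tropical pair of pants $\pp=\bigcup Y_i\times\Sigma_i$. We compose $\Phi$ with a homeomorphism over $\R^2$ which rounds the corners of the circles, less and less towards the vertex. Then $\pp$ is a smooth family of smooth circles over each open ray, and its central fiber is still $\Sigma$. The {\bf negative model} is
$$V_-=\{uv=1+x+y\}\subset\C^2\times(\C^*)^2,\qquad C=\{u=v=0\}.$$
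The map $(|u|^2-|v|^2,\Phi(x,y))\colon V_-\to\R^3\times\T^2$ is the quotient by the circle action $(\lambda u,\lambda^{-1}v)$, and $f_-$ is its first component. Thus $V_-\setminus C$ is a principal circle bundle over the complement of $\{0\}\times\pp$, and we give it the structure of a smooth bundle.

Finally, take affine functions $\ell_j(\xi,\eta)=\eta+\la\nu_j,\xi\ra+c_j$ on $\R^2\times\R$, for $j=0,\dots,k$, of one of the following two kinds:
\begin{itemize}
\item $\nu_j=(0,0),(1,0),(0,1)$ and all $c_j=0$;
\item $\nu_0=0$ and $c_0=0$, while $\nu_1,\dots,\nu_k$ generate the rays in the fan of $S=\CP^2$ or $\CP^1\times\CP^1$ and $c_1=\dots=c_k=1$.
\end{itemize}
The toric manifold with moment polyhedron $\{\ell_j\ge0\}$ is
$$\{z\in\C^{k+1} : |z_j|^2=\ell_j(\xi,\eta)\text{ for some }(\xi,\eta)\text{ and all }j\}\,/\,G,$$
where $G$ is the kernel of the map $\T^{k+1}\to\T^3$ given by the vectors $(\nu_j,1)$. It is $\C^3$ in the first case. In the second it is the total space of the canonical bundle $K_S$, with zero section $S=\{z_0=0\}$. Put $w=\prod z_j$. On each vertical ray of the polyhedron $|w|^2=\prod\ell_j$ increases from $0$ to $\infty$. Hence $(\xi,w)$ is the quotient map onto $\R^2\times\C$ for the $2$-torus preserving $w$. The {\bf toric model} is
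$$V=\{w\ne-1\},\qquad f=(\xi,\ \log|1+w|),$$
and $C$ is the locus where at least two of the $z_j$ vanish. The discriminant is the projection of the $1$-skeleton of the polyhedron to $\R^2\times\{0\}$. The points with $z_1,\dots,z_k>0$ and $w<-1$ form a section. For $\C^3$ we call this the {\bf positive model} $f_+\colon V_+\to\R^3$.

\begin{lemma}\label{lemma:models}
\begin{enumerate}
\item Near a point of the discriminant which is not a vertex, every model is equivalent to $f_0$. Near a vertex, every toric model is equivalent to $f_+$.
\item The regular fibers are $3$-tori. The monodromy on their first homology is a transvection for $f_0$, and is that of a positive or negative vertex for $f_+$ or $f_-$.
\item The group $H_q(f^{-1}(b))$ is free, and specialization identifies it with the coinvariants of the local monodromy at $b$ on $H_q(\T^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
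(1) At a vertex of a toric polyhedron three functions $\ell_a,\ell_b,\ell_c$ vanish. Over a neighborhood of its image the other $z_j$ are non-zero, and we use $G$ to make them positive. Send a point to the point with the same $\xi$, the same $|w|$ and the same arguments of $z_a,z_b,z_c$ in the copy of $\C^3$ defined by $\ell_a,\ell_b,\ell_c$. This is a homeomorphism. It is a diffeomorphism off $C$, because $(\xi,w,\arg z_b,\arg z_c)$ are coordinates on both sides where $z_bz_c\ne0$.

Now let $U$ be a small ball around a point on an edge of the discriminant of $f_0$, $f_-$ or $f_+$. A circle acts on $f^{-1}(U)$ with quotient $U\times\T^2$, fixing $C$ and acting freely elsewhere. For $f_0$ and $f_-$ the action is $(\lambda u,\lambda^{-1}v)$. For the edge $z_0=z_1=0$ of $f_+$ it is $(\lambda z_0,\lambda^{-1}z_1)$, and the quotient map is $(f,\arg(1+w),\arg z_2)$. In each case $C$ projects to a smooth family of embedded essential circles in $\T^2$, parameterized by an arc. We straighten this family by a fiberwise diffeomorphism. By the Gysin sequence, a circle bundle on its complement is determined by its degrees on a regular fiber $\T^2$ and on a linking sphere. These are $0$ and $\pm1$, and inverting the action changes the sign. So the smooth principal bundles are isomorphic in all three cases. An isomorphism extends continuously over $C$ since the quotient maps are proper and injective on $C$.

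(2) The circle bundle of $V_0$ is trivialized by $\arg u$ where $|u|>|v|$ and by $-\arg v$ where $|u|<|v|$. The two differ by $\arg(1+x)$, whose degree on the $x$-circle jumps by one across $|x|=1$. So the monodromy around an edge is $T_{m,\pm n}$, where $m$ is the class of the orbit and $n$ vanishes on $m$ and on the critical circle. The three edges of $f_-$ share $m$, and any two of their $n$'s form a basis of $m^\perp$. The edges of $f_+$ share $n=d\arg(1+w)/2\pi$, and any two of their $m$'s form a basis of $n^\perp$. The relation between the meridians fixes the signs.

(3) The specialization is a quotient map of $\T^3$. Over an edge it collapses the $m$-circles in the subtorus $n^\perp$. Over a positive vertex it collapses that subtorus to a point. Over a negative vertex it collapses the $m$-circles lying over $\Sigma$. In each case the quotient has $H_1=\Lambda/\la m_i\ra$, $H_2=\check\Lambda/\la n_i\ra$ and $H_3=\Z$, where $i$ runs over the edges at $b$.
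\end{proof}

\subsection{Fibrations and their graphs}
An {\bf SYZ fibration} is a proper map $f\colon X\to B$ from a topological $6$-manifold, with a closed set $C\subset X$ and a smooth structure on $X\setminus C$, such that
\begin{itemize}
\item locally over $B$ it is equivalent to the restriction of $f_0$, $f_+$ or $f_-$ over an open subset of $\R^3$;
\item it has a smooth section $B\to X\setminus C$.
\end{itemize}
The base will be $S^3$ or an open subset of it. For closed simply connected $X$ this is no restriction, since the section forces the base to be simply connected. The discriminant $\Delta=f(C)$ and the first homology $L$ of the regular fibers form a monodromy graph. Two SYZ fibrations are {\bf dual} if they have the same discriminant and dual local systems.

By Hatcher's theorems \cite{H1,H2} the group of diffeomorphisms of $\T^3$ fixing the origin is homotopy equivalent to $\GL_3(\Z)$. So a smooth $\T^3$-bundle with a section is isomorphic to the linear bundle $L\otimes\R/\Z$ with its zero section, by a map inducing the identity on $L$. In particular, dual SYZ fibrations are bundles of dual tori over $B_0$.

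We need a relative form of Gross's compactification theorem \cite[Theorem 2.1]{G3}, cf.~also \cite[\S2]{Baier}.

\begin{lemma}\label{lemma:extension}
Let $(\Delta,L)$ be a monodromy graph. Let $B_1\subset B$ be a compact $3$-dimensional submanifold, possibly empty, whose boundary misses the vertices and is transverse to the edges. Then an SYZ fibration with monodromy $(\Delta,L)$ over a neighborhood of $B_1$ extends, after shrinking the neighborhood, to one over $B$ with monodromy $(\Delta,L)$.
\end{lemma}

\begin{proof}
Add to $B_1$ a small ball around each remaining vertex and around one point of each remaining circle. Put the appropriate models over these balls, with local sections, and identify their local systems with $L$. The rest of $\Delta$ consists of disjoint arcs.

By Lemma~\ref{lemma:models} the fibration is equivalent to $f_0$ near each end of an arc. The maps $u\leftrightarrow v$ and $y\mapsto cy^{\pm1}$ of $V_0$ let us reflect the normal disc and reflect or translate the axis. So we may assume that the two end charts, after shrinking, extend to a chart on a thin tube around the arc. Put $f_0$ over the tube and glue it at the first end. This identifies its local system with $L$ along the whole tube.

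At the second end we now have two identifications with $L$. They differ by an element of $\GL(\Lambda)$ commuting with the monodromy. In the fiber coordinates $(\arg u,\arg y,\arg x)$ this is an upper triangular matrix whose first and last diagonal entries agree. Write $\hat x=x/|x|$ and $\hat y=y/|y|$. The group of these matrices is generated by the actions of
$$(u,v)\mapsto(\hat yu,\hat y^{-1}v),\qquad (u,v)\mapsto(\hat xu,\hat x^{-1}v),\qquad y\mapsto\hat xy,\qquad y\mapsto\bar y$$
and of complex conjugation. All five are diffeomorphisms of $V_0$ preserving $f_0$. Hence we can glue at the second end compatibly with $L$. A singular fiber of $f_0$ stays connected when $C$ is removed, so the sections at the two ends can be joined over the arc. They then extend over a thinner tube, since $f_0$ is a submersion off $C$.

The fibration is now defined near a compact smooth neighborhood $N$ of $B_1\cup\Delta$. Near $\partial N$ it is a smooth torus bundle with a section, so we can extend it over $B\setminus N$ by $L\otimes\R/\Z$.
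\end{proof}

\subsection{The total space and its cohomology}
We use the following results of Kirby and Siebenmann \cite[Essays I, IV, V]{KS}. In dimension at least $5$, concordance classes of smooth structures correspond, compatibly with restriction to open sets, to homotopy classes of lifts of the stable tangent bundle from $BTOP$ to $BO$. Concordant structures are isotopic. The only non-trivial homotopy group of $TOP/O$ in degrees $\le6$ is $\pi_3=\Z/2$.

\begin{lemma}\label{lemma:smoothing}
Every open subset $U$ of the total space of an SYZ fibration has a smooth structure whose restriction to $U\setminus C$ is concordant to the given one. It is unique up to isotopy.
\end{lemma}

\begin{proof}
The obstructions to existence and uniqueness lie in $H^4(U,U\setminus C;\Z/2)$ and $H^3(U,U\setminus C;\Z/2)$. By duality these are the Borel-Moore homology groups of the $2$-dimensional polyhedron $U\cap C$ in degrees $2$ and $3$. The second group is zero. An element of the first is determined by its multiplicities at the points over the open edges of $\Delta$, since the rest of $C$ has dimension at most one. There the obstruction vanishes because $V_0$ is smooth.
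\end{proof}

We always give $X$ this smooth structure and orient it by the orientations of $B$ and $\Lambda$. By Lemma~\ref{lemma:models}\,(3), for any abelian group $A$ we have
\begin{equation}\label{eq:simple}
R^qf_*A=\iota_*\Hom(\wedge^qL,A).
\end{equation}
For any local system $\mathcal L$ on $B_0$, the Leray sequence of $\iota$ identifies $H^1(B,\iota_*\mathcal L)$ with the subgroup of those classes in $H^1(B_0,\mathcal L)$ that vanish near every point of $\Delta$.

The next statement is the easy half of the main theorem. The computation in part (2) is that of \cite{G1,G2}.

\begin{proposition}\label{prop:necessary}
Let $f\colon X\to S^3$ be an SYZ fibration with $v_+$ positive and $v_-$ negative vertices.
\begin{enumerate}
\item $X$ is spin, $b_3(X)>0$ and $\chi(X)=v_+-v_-$.
\item If $\check f\colon\check X\to S^3$ is dual to $f$ and $X,\check X$ are simply connected, then they satisfy \eqref{eq:mirror}. In particular, $\chi(X)=2b_2(X)-2b_2(\check X)$.
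\end{enumerate}
\end{proposition}

\begin{proof}
(1) The tangent bundle of $L\otimes\R/\Z$ is pulled back from $B_0$. Restriction to $B_0$ is injective on $H^0(B,R^2f_*\Z/2)$ and on $H^1(B,R^1f_*\Z/2)$ by \eqref{eq:simple}. So by the Leray sequence $w_2(X)$ comes from $H^2(B;\Z/2)=0$. A regular fiber meets the section once, so $b_3(X)>0$. The fibers over the vertices have Euler characteristic $\pm1$, according to the sign, and all others have Euler characteristic $0$.

(2) Consider $E_2^{p,q}=H^p(B,R^qf_*\Z)$. Rows $0$ and $3$ are $H^*(S^3)$. By \eqref{eq:simple}, passing to $\check f$ exchanges rows $1$ and $2$. From $H^1(X)=H^5(X)=0$ we get $E_2^{0,1}=E_2^{3,2}=0$, and the same argument for $\check X$ gives $E_2^{0,2}=E_2^{3,1}=0$. The section splits off row $0$, and its Poincar\'e dual restricts to a generator of $E_2^{0,3}$. Thus the sequence degenerates, with $H^2(X)=E_2^{1,1}$ and $H^4(X)=E_2^{2,2}$, and likewise for $\check X$. The Leray filtration $F^3\subset F^2\subset F^1\subset H^3(X)$ therefore has the successive quotients
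\begin{equation}\label{eq:leray}
\Z,\qquad H^4(\check X),\qquad H^2(\check X),\qquad\Z.
\end{equation}
The first is split off by the section and the last two are free, so $H^3(X)$ is their direct sum. Since $\Tors H^3(X)\cong\Tors H_2(X)$ and $H^4(\check X)\cong H_2(\check X)$, this and the symmetric statement give \eqref{eq:mirror}.
\end{proof}

\subsection{Colorings of the discriminant}
We call an SYZ fibration {\bf full} if $\rho$ maps onto $\SL(\Lambda)$. Then $\Lambda$ and $\check\Lambda$ have zero coinvariants. We will describe $H:=H_2(X)$ by an analog of Fox colorings of a knot.

A {\bf coloring} by an abelian group $A$ is an extension of $\pi$-modules
$$0\to A\to E\to\Lambda\to0,$$
with trivial action on $A$, such that every meridian $\gamma$ with $\rho(\gamma)=T_{m,n}$ acts by
$$\gamma x=x+\la n,\bar x\ra\mu$$
for some lift $\mu\in E$ of $m$. Here $\bar x$ is the image of $x$ in $\Lambda$. We say that $\gamma$ has {\bf color} $(\mu,n)$.

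At a vertex each $n_i$ vanishes on each $m_j$, so the relation between the three meridians reads $\sum n_i\otimes\mu_i=0$. That is,
\begin{equation}\label{eq:vertex}
\begin{aligned}
\mu_1+\mu_2+\mu_3=0&\quad\text{at a positive vertex,}\\
\mu_1=\mu_2=\mu_3&\quad\text{at a negative vertex.}
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:colorings}
Let $f\colon X\to S^3$ be full, and let $D\subset B$ be a closed ball whose boundary misses the vertices and is transverse to the edges.
\begin{enumerate}
\item $X$ is simply connected. So is $f^{-1}(B\setminus D)$, if $\pi_1(B_0\setminus D)$ maps onto $\SL(\Lambda)$.
\item Isomorphism classes of colorings by $A$ are in bijection, naturally in $A$, with $H^2(X;A)=\Hom(H,A)$.
\item If the coloring of $\alpha\in H^2(X;A)$ splits over $D\setminus\Delta$, then $\alpha$ is the extension by zero of a class in $H^2_c(f^{-1}(B\setminus D);A)$.
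\end{enumerate}
\end{proposition}

\begin{proof}
(1) The set $f^{-1}(\Delta)$ has codimension $2$, so $\pi_1(f^{-1}(B_0))=\Lambda\rtimes\pi$ maps onto $\pi_1(X)$. The factor $\pi$ dies because the section extends over the simply connected base. Hence $\pi_1(X)$ is a quotient of the coinvariants of $\Lambda$. The same argument works over $B\setminus D$.

(2) We have $H^0(B,R^2f_*A)=0$ by fullness and $H^2(B;A)=0$, and the section splits off row $0$ of the Leray sequence. So $H^2(X;A)=H^1(B,\iota_*\Hom(L,A))$. This group classifies the extensions of $L$ by $A$ on $B_0$ which split near every point of $\Delta$. Such an extension is a coloring: given a local splitting $s$, take $\mu=s(m)$. Conversely, near a point of $\Delta$ the relations \eqref{eq:vertex} allow us to choose a splitting $s\colon\Lambda\to E$ of abelian groups with $s(m_i)=\mu_i$. It commutes with the local meridians.

(3) The restriction of $\alpha$ to $f^{-1}(D)$ has zero image in $H^0(D,R^2f_*A)$. Its class in $H^1(D,R^1f_*A)$ vanishes by assumption, and $H^2(D;A)=0$. So the restriction is zero, and we use the exact sequence of the pair.
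\end{proof}

Let $0\to H\to\Gamma\to\Lambda\to0$ be the {\bf universal coloring}, which corresponds to the identity of $H$. The coloring of $\alpha\colon H\to A$ is its pushout. The next lemma is the source of all the flexibility.

\begin{lemma}\label{lemma:all_colors}
Let $f$ be full. For every transvection $T_{m,n}$ and every lift $\mu\in\Gamma$ of $m$, some meridian has color $(\mu,n)$.
\end{lemma}

\begin{proof}
An element of $\ker\rho$ acts on $\Gamma$ as a translation $x\mapsto x+h(\bar x)$ with $h\in\Hom(\Lambda,H)$. We first show that all $h$ occur. Those that occur form a subgroup stable under composition with $\SL(\Lambda)$. The differences $T_{e_i,e_j^*}-1$ generate the ring $\operatorname{End}(\Lambda)$, so this subgroup is $\Hom(\Lambda,H')$ for some $H'\subseteq H$.

The action of $\pi$ on $E=\Gamma/H'$ factors through $\SL(\Lambda)$. Conjugates of meridians are meridians, so every $T_{m,n}$ is the image of one, and it acts on $E$ with some color $(\mu(m,n),n)$. If $n_1,n_2$ is a basis of $m^\perp$, the relation $T_{m,n_1}T_{m,n_2}=T_{m,n_1+n_2}$ gives $\mu(m,n_1)=\mu(m,n_2)$ as in \eqref{eq:vertex}. So $d_i:=\mu(e_i,e_j^*)$ does not depend on $j$. The span of $d_1,d_2,d_3$ maps isomorphically to $\Lambda$ and is preserved by the elementary transvections. Hence $E$ is a split coloring. It corresponds to the projection $H\to H/H'$, which must then be zero. Thus $H'=H$.

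Now take a meridian with monodromy $T_{m,n}$, say of color $(\mu_0,n)$. Conjugating it by an element which acts as the translation by $h$ changes the color to $(\mu_0+h(m),n)$. Since $m$ is primitive, $h(m)$ can be any element of $H$.
\end{proof}

\section{The mirror pairs and their construction}

\subsection{Topological mirror pairs}
We say that a manifold {\bf carries} an SYZ fibration if it is homeomorphic to the total space.

\begin{theorem}\label{thm:main}
Two closed simply connected smooth $6$-manifolds $M$ and $\check M$ carry dual SYZ fibrations if and only if they are spin and satisfy \eqref{eq:mirror}, that is,
$$H^{\mathrm{odd}}(M;\Z)\cong H^{\mathrm{even}}(\check M;\Z)\quad\text{and}\quad H^{\mathrm{even}}(M;\Z)\cong H^{\mathrm{odd}}(\check M;\Z)$$
as abelian groups.
\end{theorem}

A simply connected Calabi-Yau threefold is spin and has $b_2=h^{1,1}$ and $b_3=2h^{2,1}+2$. This gives the following special case.

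\begin{corollary}
Two simply connected Calabi-Yau threefolds carry dual SYZ fibrations if and only if their Hodge numbers $h^{1,1}$ and $h^{2,1}$ are exchanged and their groups $\Tors H_2$ are isomorphic.
\end{corollary}

\begin{corollary}
A closed simply connected smooth $6$-manifold $M$ carries an SYZ fibration if and only if it is spin and $b_3(M)>0$. In particular, every simply connected Calabi-Yau threefold carries one.
\end{corollary}

\begin{proof}
The conditions are necessary by Proposition~\ref{prop:necessary}. For the converse, note that $b_3(M)$ is even. Apply Proposition~\ref{prop:realization} below to $A=H_2(M)$ and $\check A=\Z^{b_3(M)/2-1}\oplus\Tors A$. The resulting manifold $\check X$ and $M$ satisfy the conditions of the theorem.
\end{proof}

Near a large complex structure limit one expects the Leray filtration of the fibration to be the monodromy weight filtration \cite{G1}. We can prescribe the Leray filtration too.

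\begin{corollary}
In Theorem~\ref{thm:main}, let $W\subset H^3(M)/\Tors$ be a primitive Lagrangian sublattice and let $\phi\in W$ be a primitive vector. The fibration can be chosen so that its fiber is Poincar\'e dual to $\pm\phi$ and its Leray filtration modulo torsion is $\Z\phi\subset W\subset\phi^\perp$. Such data can be prescribed on $\check M$ at the same time.
\end{corollary}

\begin{proof}
The Leray filtration is multiplicative and $F^4=0$. So by \eqref{eq:leray} it is a flag of the stated kind. The group $\operatorname{Sp}_{2g}(\Z)$, where $2g=b_3(M)$, is transitive on such flags. By \cite[Theorem 1]{Wall}, $M$ is the connected sum of $\#_g(S^3\times S^3)$ and a manifold with $b_3=0$. Every element of $\operatorname{Sp}_{2g}(\Z)$ is induced by a diffeomorphism of $\#_g(S^3\times S^3)$ \cite[Theorem 2]{K1}, which we may take to fix a disc. So we can precompose each of the two fibrations with a suitable diffeomorphism. This does not affect duality.
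\end{proof}

\begin{remark}
A threefold is far from determining its topological SYZ mirror. The quintic is dual to the mirror quintic, but also to $\#_{101}(S^2\times S^4)\,\#\,\#_2(S^3\times S^3)$ and to infinitely many other manifolds. A simply connected rigid Calabi-Yau threefold with torsion-free homology is dual to the connected sum of $h^{1,1}+1$ copies of $S^3\times S^3$.
\end{remark}

\subsection{Spin six-manifolds}
For a finitely generated abelian group $A$ put
$$\Omega(A):=\Omega_6^{\mathrm{Spin}}(K(A,2),\mathrm{pt}).$$
Since $\Omega_6^{\mathrm{Spin}}=0$, this is also the absolute bordism group. Let $U$ be a spin $6$-manifold and $\beta\in H^2_c(U;A)$. Represent $\beta$ by a map $(N,\partial N)\to(K(A,2),\mathrm{pt})$, where $N\subseteq U$ is a large compact submanifold. This defines a class $[U,\beta]\in\Omega(A)$. It is additive under disjoint unions, and it does not change when $\beta$ is extended by zero along an open spin embedding. A simply connected oriented manifold has at most one spin structure. Together with Lemma~\ref{lemma:smoothing} this gives the following {\bf locality} property. If $\alpha\in H^2(X;A)$ is extended by zero from a class $\beta$ on a simply connected open subset $U$ of the total space of an SYZ fibration, then $[X,\alpha]=[U,\beta]$ does not depend on the part of the fibration outside $U$.

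We quote two known facts.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item Let $M_0,M_1$ be closed simply connected smooth spin $6$-manifolds with the same Euler characteristic. If there are isomorphisms $\alpha_i\colon H_2(M_i)\to A$ with $[M_0,\alpha_0]=[M_1,\alpha_1]$, then $M_0$ and $M_1$ are diffeomorphic.
\item Send $[M,z]\in\Omega(\Z)$ to a $4$-dimensional submanifold dual to $z$, with signature $\sigma$ and normal Euler class $c$. Then $(\sigma,(c^2-\sigma)/8)$ defines an isomorphism $\Omega(\Z)\cong\Omega_4^{\mathrm{Spin}^c}\cong\Z^2$.
\end{enumerate}
\end{proposition}

Part (1) is \cite[Theorem D]{K2} for the normal $2$-type $K(A,2)\times B\mathrm{Spin}$; see also \cite{Wall,Zhubr}. For part (2) see \cite{Stong}. The zero sections of $K_{\CP^2}$ and $K_{\CP^1\times\CP^1}$ have the invariants $(1,1)$ and $(0,1)$. So the Thom classes of these two bundles give a basis of $\Omega(\Z)$.

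The groups $\Omega(A)$ were studied by Zhubr \cite{Zhubr}. We need only the following statement, which we prove directly.

\begin{lemma}\label{lemma:generators}
The group $\Omega(A)$ is generated by the images of the maps $\Omega(\Z)\to\Omega(A)$ induced by the elements $a\in A=\Hom(\Z,A)$.
\end{lemma}

\begin{proof}
Let $\Omega'$ be the subgroup they generate, and put $K=K(A,2)$. Let $g_k(a)\in H_{2k}(K)$ be the image of $[\CP^k]$ under $a\colon\CP^\infty\to K$. In the Pontryagin ring these classes satisfy the divided power identities
$$g_k(a+b)=\sum_i g_i(a)g_{k-i}(b),\qquad g_k(-a)=(-1)^kg_k(a),\qquad a\,g_2(a)=3g_3(a).$$
By \cite{EM}, $H_3(K)=0$, and $H_4(K)$ and $H_6(K)$ are generated by products of the $g_k(a)$. (For $A=\Z/r$ use the fibration $\CP^\infty\to K\to K(\Z,3)$, whose base has no homology in degrees $2,4,6$. Then apply the K\"unneth formula.) The reduced Atiyah-Hirzebruch spectral sequence has four terms in degree $6$:
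$$H_6(K),\qquad H_5(K;\Z/2),\qquad H_4(K;\Z/2),\qquad H_2(K;\Omega_4^{\mathrm{Spin}}).$$
We go through them in this order.

Step 1: the fundamental class of a spin manifold lies in the span $P\subseteq H_6(K)$ of the classes $g_3(a)$. Expanding $g_3(a+b+c)$ shows that $abc\in P$. So $\theta(a,b):=g_2(a)b$ is bilinear modulo $P$, and its values generate $H_6(K)/P$. It vanishes for $a=b$, and expanding $g_3(a-b)$ shows that it is symmetric. Thus $\theta$ is a surjection $\wedge^2(A/2A)\to H_6(K)/P$. For $x,y\in H^2(K;\Z/2)$ the class $x^2y+xy^2$ vanishes on $P$ and takes the value $x(a)y(b)+x(b)y(a)$ on $\theta(a,b)$. Hence $P$ is the common kernel of these classes. But
$$x^2y+xy^2=\Sq^2(xy)+\Sq^1(x\Sq^1y)$$
vanishes on a closed spin $6$-manifold by Wu's formula. This proves the claim. Since $\CP^3$ is spin, every element of $\Omega(A)$ has zero fundamental class after subtracting an element of $\Omega'$.

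Step 2: the term $H_5(K;\Z/2)$ does not survive. The differentials
$$H_7(K)\to H_5(K;\Z/2)\to H_3(K;\Z/2)$$
are dual to $\Sq^2$, the first after reduction modulo $2$ \cite{Teichner}. To prove exactness, let $t\in H^5(K;\Z/2)$ be such that $\Sq^2t$ vanishes on integral classes. We have to show that $t\in\Sq^2H^3(K;\Z/2)$. The assumption gives $\Sq^3t=\Sq^1\Sq^2t=0$. By \cite{Serre}, below degree $9$ the ring $H^*(K;\Z/2)$ is polynomial on classes $x_i$ of degree $2$, classes $y_j$ of degree $3$ with $\Sq^1y_j=0$, and the classes $\Sq^2y_j$. We have $\Sq^3\Sq^2=0$ and
$$\Sq^3(x_iy_j)=x_iy_j^2+\Sq^1x_i\cdot\Sq^2y_j.$$
The latter elements are linearly independent. So $t$ is a combination of the $\Sq^2y_j$.

Step 3: the remaining terms come from $\CP^\infty$. They are generated by the classes $g_2(a)$ and $g_1(a)$ respectively. No non-zero differential leaves these two positions, for $K$ or for $\CP^\infty$. By naturality the corresponding part of the filtration of $\Omega(A)$ lies in $\Omega'$.
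\end{proof}

\subsection{Fiber sums, zippers and the proof of Theorem~\ref{thm:main}}
Fix finitely generated abelian groups $A$ and $\check A$. A {\bf marked pair} consists of dual full SYZ fibrations $X\to S^3$ and $\check X\to S^3$ together with homomorphisms
$$\alpha\colon H=H_2(X)\to A,\qquad\check\alpha\colon\check H=H_2(\check X)\to\check A.$$
Its {\bf class} is $([X,\alpha],[\check X,\check\alpha])\in\Omega(A)\oplus\Omega(\check A)$. Reversing the orientation of the base changes the sign of the class. By Propositions~\ref{prop:necessary} and~\ref{prop:colorings}, every marked pair satisfies
\begin{equation}\label{eq:balance}
\Tors H\cong\Tors\check H,\qquad 2(\rk H-\rk\check H)=v_+-v_-.
\end{equation}

\begin{lemma}\label{lemma:sum}
Two marked pairs with markings $(\alpha',\check\alpha')$ and $(\alpha'',\check\alpha'')$ have a {\bf fiber sum}. This is a marked pair whose class is the sum of their classes. There is an exact sequence
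$$0\to H'\oplus H''\to H\to\Lambda\to0,$$
and $\alpha$ restricts to $\alpha'$ on $H'$ and to $\alpha''$ on $H''$. The same holds on the dual side.
\end{lemma}

\begin{proof}
Remove from each base a ball disjoint from the discriminant. Over these balls trivialize the fibrations, using the sections and $\Lambda$, and glue the complements along $S^2\times\T^3$. Do the same on the dual side with $\check\Lambda$. The result is a pair of dual full fibrations over $S^3\#S^3$.

Let $U'\subset X'$ and $U''\subset X''$ be the two open complements. They are simply connected. We have $H_2(X',U')=0$, and the section maps to a generator of $H_3(X',U')=\Z$. So $H_2(U')=H'$. The map $H_2(S^2\times\T^3)\to H'$ factors through the coinvariants of $\wedge^2\Lambda$ and is therefore zero. The same applies to $U''$, and the Mayer-Vietoris sequence gives the exact sequence.

By Proposition~\ref{prop:colorings}\,(3), $\alpha'$ and $\alpha''$ come from compactly supported classes on $U'$ and $U''$. Let $\alpha$ be the sum of their extensions by zero to $X$. It has the stated restrictions, and $[X,\alpha]=[X',\alpha']+[X'',\alpha'']$ by locality. We define $\check\alpha$ in the same way.
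\end{proof}

\begin{lemma}\label{lemma:zip}
Given a marked pair and $v\in\ker\alpha$, there is a marked pair $(X',\check X')$ of the same class with the following properties.
\begin{enumerate}
\item $H'=H/\la v\ra$, and $\alpha'$ is induced by $\alpha$.
\item There is a surjection $q\colon\check H'\to\check H$ with $\check\alpha'=\check\alpha\circ q$.
\item If $v$ has infinite order, then $\rk\check H'=\rk\check H$. If in addition $v$ spans a direct summand of $H$, then $q$ is an isomorphism.
\end{enumerate}
\end{lemma}

We call this operation {\bf zipping along} $v$. By symmetry we can also zip along elements of $\ker\check\alpha$.

\begin{proof}
Step 1: the new graph. Choose a primitive $m\in\Lambda$, a basis $n_1,n_2$ of $m^\perp$ and a lift $\mu\in\Gamma$ of $m$. By Lemma~\ref{lemma:all_colors} there are meridians $\gamma_1$ and $\gamma_2$ of colors $(\mu,n_1)$ and $(\mu+v,n_2)$. In general position their two paths form an embedded arc which joins two points of $\Delta$ through the base point. A regular neighborhood $D$ of this arc is a ball, and we can identify
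$$(D,D\cap\Delta)\cong(D^2\times[0,1],\ \{p_1,p_2\}\times[0,1])$$
so that $\gamma_1,\gamma_2$ become the standard free generators of $\pi_1(D\setminus\Delta)$. Move the base point to $\partial D$. The group $\pi_1(\partial D\setminus\Delta)$ is generated by meridians $\delta_1,\delta_2$ at the bottom and $\delta_3,\delta_4$ at the top, with $\delta_1\delta_2\delta_3\delta_4=1$. They map to $\gamma_1,\gamma_2,\gamma_2^{-1},\gamma_1^{-1}$.

Let $\Delta'$ be obtained by merging the two strands along their middle thirds. This creates two vertices and a new edge with meridian $\delta_1\delta_2$. The complement $D\setminus\Delta'$ deformation retracts to $\partial D\setminus\Delta$. By van Kampen's theorem
$$\pi':=\pi_1(B\setminus\Delta')=\pi_1(B_0\setminus D),\qquad\pi=\pi'/\la\!\la\delta_2\delta_3\ra\!\ra.$$
Pull $\rho$ back to $\pi'$. It is still surjective, the new edge has monodromy $T_{m,n_1+n_2}$, and both new vertices are negative. By Lemma~\ref{lemma:extension} we get dual full fibrations $X',\check X'$ which agree with $X,\check X$ over $B\setminus D$.

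Step 2: colorings of $X'$. Take a coloring of $X$ given by $\varphi\colon H\to A_0$, for any abelian group $A_0$. Let $(\mu_1,n_1)$ and $(\mu_2,n_2)$ be the colors of $\gamma_1$ and $\gamma_2$, so that $\mu_2-\mu_1=\varphi(v)$. In the pullback to $\pi'$ the new meridian acts by
$$x\mapsto x+\la n_1,\bar x\ra\mu_1+\la n_2,\bar x\ra\mu_2.$$
So the pullback is a coloring if and only if $\mu_1=\mu_2$, that is, $\varphi(v)=0$. Conversely, in any coloring of $X'$ the four $\delta_i$ have colors $(\mu',n_1)$, $(\mu',n_2)$, $(\mu',-n_2)$, $(\mu',-n_1)$ with one and the same $\mu'$, by \eqref{eq:vertex}. Hence $\delta_2\delta_3$ acts trivially, and the coloring is pulled back from $\pi$. We have found a natural bijection
$$\Hom(H',A_0)=\Hom(H/\la v\ra,A_0).$$
Thus $H'=H/\la v\ra$, and we define $\alpha'$ as in (1).

Step 3: colorings of $\check X'$. In a coloring $\check E$ of $\check X$ the meridian $\gamma_i$ acts by $y\mapsto y-\la\bar y,m\ra\tilde n_i$, where $\tilde n_i$ lifts $n_i$. Then $\gamma_1\gamma_2$ acts by $y\mapsto y-\la\bar y,m\ra(\tilde n_1+\tilde n_2)$. So every coloring pulls back to a coloring. Since $\pi'\to\pi$ is onto, this is a natural injection $\Hom(\check H,A_0)\to\Hom(\check H',A_0)$. It is therefore induced by a surjection $q$, and we define $\check\alpha'$ as in (2).

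Step 4: the class is unchanged. The coloring of $\alpha$ splits over $D\setminus\Delta$: take any splitting of abelian groups with $s(m)=\mu_1=\mu_2$. So does the coloring of $\check\alpha$: take $s(n_i)=\tilde n_i$. By Proposition~\ref{prop:colorings}, $\alpha$ is extended by zero from a class $\beta$ on the simply connected set $U=f^{-1}(B\setminus D)$. This is also an open subset of $X'$. The extension of $\beta$ by zero to $X'$ agrees with $\alpha$ on $U$, so it has the same coloring over $B_0\setminus D$. The fundamental group of this set is $\pi'$, so the extension is $\alpha'$. By locality $[X',\alpha']=[U,\beta]=[X,\alpha]$. The same argument applies to $\check\alpha$.

Step 5: proof of (3). Zipping lowers $v_+-v_-$ by $2$. If $v$ has infinite order, it lowers $\rk H$ by $1$, and \eqref{eq:balance} gives $\rk\check H'=\rk\check H$. If $v$ also spans a direct summand, then
$$\Tors\check H'\cong\Tors H'\cong\Tors H\cong\Tors\check H.$$
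So $q$ is a surjection between isomorphic finitely generated abelian groups, and hence an isomorphism.
\end{proof}

\begin{proposition}\label{prop:realization}
Suppose that $\Tors A\cong\Tors\check A$. Then every element of $\Omega(A)\oplus\Omega(\check A)$ is the class of a marked pair in which $\alpha$ and $\check\alpha$ are isomorphisms.
\end{proposition}

\begin{proof}
Step 1: every element is the class of a marked pair with $H$ and $\check H$ free. Let $S=\CP^2$ or $\CP^1\times\CP^1$. Restrict the toric model of $K_S$ over a large ball $B_1$ containing the image of $S$. Double the ball together with its graph and local system. In the second copy add six unknotted circles, lying in disjoint small balls, with the elementary transvections as monodromies. This is a monodromy graph in $S^3$ with $\rho$ surjective. By Lemma~\ref{lemma:extension} the toric model extends to a full fibration $X$, and a dual fibration $\check X$ exists as well.

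Mark $X$ by the Poincar\'e dual $z\colon H\to\Z$ of $S$, and mark $\check X$ by zero. By locality $[X,z]$ is the class given by the Thom class of $K_S$. Since $z$ vanishes on torsion, we can zip along torsion elements until $H$ is free, without changing the class. Then $\check H$ is free by \eqref{eq:balance}.

Now compose $z$ with the maps $\Z\to A$. By Proposition~\ref{prop:known}\,(2) and Lemma~\ref{lemma:generators}, the classes obtained from the two surfaces generate $\Omega(A)\oplus0$. Exchanging the roles of $X$ and $\check X$ gives generators of $0\oplus\Omega(\check A)$. Fiber sums and reversals of orientation keep $H$ and $\check H$ free, so the claim follows.

Step 2: there is a marked pair, of some class, in which both markings are isomorphisms. We work with zero markings until the end of this step. Fiber sums of the pairs above give a pair with $H$ and $\check H$ free, and of ranks so large that $\rk\check H\ge\rk\check A$ and
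$$A\cong H/\la k_1h_1,\dots,k_rh_r\ra,$$
where $k_i\ge1$ and the $h_i$ are part of a basis. Zip along $k_1h_1,\dots,k_rh_r$ in turn. Each has infinite order when its turn comes. So we arrive at $H\cong A$ without changing $\rk\check H$. By \eqref{eq:balance} and the assumption on torsion, we now have $\check H\cong\check A\oplus\Z^s$. Zip on the dual side along a basis of $\Z^s$. By Lemma~\ref{lemma:zip}\,(3) this leaves $H$ unchanged. Finally choose isomorphisms $H\cong A$ and $\check H\cong\check A$ as the markings.

Step 3: correcting the class. Take the fiber sum of the pair from Step 2 with a pair from Step 1, chosen so that the sum has the required class. By Lemma~\ref{lemma:sum}, $H$ contains a subgroup with free quotient which $\alpha$ maps isomorphically onto $A$. So $H\cong A\oplus\ker\alpha$ with $\ker\alpha$ free, and similarly for $\check H$. Zip along a basis of $\ker\alpha$. By Lemma~\ref{lemma:zip} this makes $\alpha$ an isomorphism, and it changes neither the class nor $(\check H,\check\alpha)$. Then zip along a basis of $\ker\check\alpha$. This makes $\check\alpha$ an isomorphism, and it changes neither the class nor $(H,\alpha)$.
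\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The conditions are necessary by Proposition~\ref{prop:necessary}. Conversely, let $M$ and $\check M$ be spin and satisfy \eqref{eq:mirror}. Orient them, and apply Proposition~\ref{prop:realization} to $A=H_2(M)$, $\check A=H_2(\check M)$ and the class $([M,\mathrm{id}],[\check M,\mathrm{id}])$. We obtain dual SYZ fibrations whose total spaces $X$ and $\check X$ are closed, simply connected, smooth and spin. They have the same second homology groups and the same bordism classes as $M$ and $\check M$. Both pairs satisfy \eqref{eq:mirror}, so $\chi(X)=\chi(M)$ and $\chi(\check X)=\chi(\check M)$. By Proposition~\ref{prop:known}\,(1), $X$ is diffeomorphic to $M$ and $\check X$ is diffeomorphic to $\check M$.
\end{proof}

\end{document}
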